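# Points on Shimura varieties of Hodge type over finite fields: a short proof of the conjecture of Langlands and Rapoport

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Langlands and Rapoport, in Milne's form LR+, for Shimura varieties of Hodge type, and in particular for those of PEL-type. The proof rests on one statement about lifting Hodge classes and on an exchange argument for CM-types. It assumes neither the rationality conjecture nor the Hodge conjecture for CM abelian varieties.

**Contents.** Introduction. 1. Preliminaries. 2. Lifting Hodge classes. 3. Motives over $\mathbb F$. 4. The statement of Conjecture LR+. 5. Proof of Conjecture LR+ for Shimura varieties of Hodge type.

## Introduction

> *Currently, the Langlands–Rapoport Conjecture is open even for the Siegel modular varieties.*
> Kisin, Shin, and Zhu 2021.

Langlands and Rapoport (1987) predict that the points of a Shimura variety over $\mathbb F=\overline{\mathbb F}_p$ are classified by motives. Milne (2009a) attaches to a Shimura $p$-datum $(G,X)$ a set $\mathcal L(G,X)$ of $G$-motives over $\mathbb F$ with level structure. His Conjecture LR+ asks for a functorial equivariant bijection from this set to the $\mathbb F$-points of the canonical integral model.

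The main theorem of that paper (6.5, 6.6) concerns data of Hodge type whose $\mathbb F$-points inject into those of a Siegel variety. It asserts that reduction of special points extends to an equivariant injection of $\mathcal L(G,X)$ into the $\mathbb F$-points. This injection is a bijection exactly when every point is isogenous to the reduction of a special point. We prove this as Theorem 5.3. The two hypotheses are now theorems, and so LR+ follows for all $p$-data of Hodge type (5.4).

Two things have to be shown.

- An isogeny between the reductions of two CM abelian varieties must be a morphism of motives *with the same realizations*.
- A $G$-motive with level structure, which at first gives only a point of the Siegel variety, must give a point of the subvariety attached to $G$.

Both follow from Theorem 2.2. It says that Hodge classes on one lift of an abelian variety over $\mathbb F$ remain Hodge classes on any other lift whose Hodge filtration lies in the same $G$-orbit. To prove it, we join the two filtrations by a line and walk along the Gauss points of that line.

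In §3 we apply Theorem 2.2 to a unitary group in two variables. This shows that a certain cocycle on pairs of CM-types depends only on their difference, and we then write down the category of motives over $\mathbb F$ from the cocycle. In §5 we apply Theorem 2.2 to $G$ itself.

### Some history

Lemma 6.2 of Milne 2009a obtains an isomorphism of motives from an isogeny, but does not show that the two have the same realizations. This is needed to compare level structures, and the conjecture continued to be regarded as open. We use only definitions from that paper. Kisin (2017) proved the conjecture up to a twist in each isogeny class, and Kisin, Shin, and Zhu (2021) restricted the twist.

In 2026 OpenAI proved the Hodge conjecture for CM abelian varieties (2026b). Together with Milne 1999, 2002 and §6 of Langlands and Rapoport, this gives the original conjecture for certain varieties of PEL-type; see Milne 2026, 3.13.

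The closest earlier work is the proof of Milne's rationality conjecture (OpenAI 2026a; see also Madapusi 2026 and the account in Milne 2026). It too transports Weil classes between lifts. Combined with Milne 2009b, it settles the first point above. It depends on the CM lifting theorem of Kisin and Zhou for ramified groups, on uniformization of integral models (Gleason, Lim, and Xu 2022), and on the theory of Lefschetz classes. The second point is usually handled by Kisin 2017, 1.4.4, which depends on the connected components of affine Deligne–Lusztig varieties. The proof of Theorem 5.3 uses none of these results.

Several ideas are borrowed.

- Theorem 2.2 is a generic-fibre form of Rapoport–Zink uniformization, and its proof imitates Deligne's Principle B. Gleason, Lim, and Xu showed that uniformization follows from the connectedness of period domains, which is a theorem of Gleason and Lourenço (2022).
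- We prove the connectedness that we need directly. The path is the one Hartl (2011) used in equal characteristic, and the descent argument is adapted from Fargues and Fontaine.
- Determinant classes are used as in Deligne 1982 and André 1992. The reduction to relations among four CM-types recalls Hazama 2003, and the generators in Proposition 3.2 reflect the equality $P=L\cap S$ of Milne 1999.
- The lift in Proposition 5.2 is made with Breuil–Kisin modules, as in Kisin 2017, §1.1.

### Notations and conventions

Fix a prime $v\mid p$ of $\mathbb Q^{\rm al}\subset\mathbb C$, with residue field $\mathbb F$ and completion $C$. Put $W=W(\mathbb F)$ and $B=W[1/p]\subset C$, with Frobenius $\sigma$. We fix a field isomorphism $C\approx\mathbb C$ that is the identity on $\mathbb Q^{\rm al}$, so that abelian varieties over $C$ have Betti homology. Put
$$\mathbb A'=\mathbb A_f^p\times B,\qquad \mathbb A'_C=\mathbb A_f^p\times C .$$

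We use homology throughout. For an abelian variety $A_0$ over $\mathbb F$, let $D(A_0)$ be the dual of $H^1_{\rm crys}(A_0)[1/p]$, with Frobenius $F$. Its slopes lie in $[-1,0]$. Let $H(A_0)=V^p_f(A_0)\times D(A_0)$, a free $\mathbb A'$-module. If $A_0$ is the reduction of $A$, the comparison isomorphisms give
$$\mathbb A'_C\otimes_{\mathbb A'}H(A_0)\simeq\mathbb A'_C\otimes H_1(A,\mathbb Q).\tag{1}$$

The Hodge filtration is the subspace ${\rm Fil}^0$. The cocharacter $\mu_x$ has weight $0$ on $V^{0,-1}$ and weight $1$ on $V^{-1,0}$. A *tensor* on $V$ is an element of a module built from $V$ by sums, duals, and tensor, symmetric, and exterior powers.

## 1. Preliminaries

We state the results from the literature that will be used.

**1.1. Hodge classes.** Hodge tensors on abelian varieties are absolutely Hodge (Deligne 1982, 2.11). For an abelian variety with good reduction over a finite extension of $B$, the crystalline comparison isomorphism matches their $p$-adic étale and de Rham components (Blasius 1994; Moonen 1998, 5.6.3). In particular, the de Rham component is an $F$-invariant tensor on $D(A_0)$.

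**1.2. Rapoport–Zink spaces** (Rapoport and Zink 1996, Chapters 5, 6). Let $A_0$ be a principally polarized abelian variety over $\mathbb F$, and put $D=D(A_0)$. There is a smooth Berkovich space $\mathcal M$ over $C$ whose $C$-points are the principally polarized abelian schemes over $\mathcal O_C$ with a $p$-power quasi-isogeny to $A_0$ modulo $p$, respecting the polarizations up to a scalar. It has the following properties.

(a) The quasi-isogeny identifies the prime-to-$p$ homology of the universal family with $V_f^p(A_0)$. It identifies the de Rham homology with $\mathcal O_{\mathcal M}\otimes D$, and the elements of $D$ are horizontal.

(b) The Hodge filtration defines an étale, hence open, map $\pi$ from $\mathcal M$ to the Lagrangian Grassmannian of $C\otimes D$. Two $C$-points have the same image if and only if the quasi-isogeny between them lifts to $\mathcal O_C$.

(c) A fine prime-to-$p$ level structure on $A_0$ defines a map $\Theta$ from $\mathcal M$ to the Siegel variety of that level. By the Serre–Tate theorem, $\Theta$ is a local isomorphism at every $C$-point.

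**1.3. The Fargues–Fontaine curve** (Fargues and Fontaine 2018). Let $C'\supset C$ be complete and algebraically closed. Let $\mathbf B\subset B_{\rm dR}^+$ be the associated period rings, with the usual $\varphi$, $t$, and $\theta\colon B^+_{\rm dR}\to C'$. For a finite extension $L/B$, the ring $L\otimes_B\mathbf B$ is a domain, being the ring $\mathbf B$ attached to a finite extension of $\mathbb Q_p$ (ibid., §1.6).

A Lagrangian ${\rm Fil}\subset C'\otimes D$ defines a vector bundle $\mathcal E(D,{\rm Fil})$ of degree $0$ on the curve. Away from $\infty$ it is $(\mathbf B[1/t]\otimes D)^{\varphi=1}$, which becomes $\mathbf B[1/t]\otimes D$ on extending scalars. At $\infty$ it is the lattice $\theta^{-1}({\rm Fil})\subset B_{\rm dR}^+\otimes D$. A subisocrystal $D'$ defines a subbundle of degree
$$e(D')+\dim({\rm Fil}\cap(C'\otimes D')),\tag{2}$$
where $e(D')$ depends only on $D'$. Call ${\rm Fil}$ *admissible* if $\mathcal E(D,{\rm Fil})$ is semistable.

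(a) Suppose ${\rm Fil}$ is defined over a complete discretely valued field with algebraically closed residue field $k$. Then it is admissible if no subisocrystal of $W(k)[1/p]\otimes D$ defines a subbundle of positive degree (ibid., §10.5). By the Dieudonné–Manin theorem, all these subisocrystals come from $D$.

(b) The image of $\pi$ is the set of admissible points (Scholze and Weinstein 2013, 6.2.1; see also Hartl 2013). The cited theorem is for $p$-divisible groups without polarization. When ${\rm Fil}$ is Lagrangian, the polarization lifts up to isogeny, and a self-dual lattice in the Tate module makes it principal.

**1.4. Breuil–Kisin modules** (Kisin 2010, 1.2.1; Kim and Madapusi Pera 2016, 2.12, for all $p$). Let $\mathfrak S=W[[u]]$, with $\varphi(u)=u^p$. Consider finite free $\mathfrak S$-modules $\mathfrak M$ with an isomorphism $\varphi_{\mathfrak M}\colon\varphi^*\mathfrak M[\frac1{u+p}]\to\mathfrak M[\frac1{u+p}]$. There is a fully faithful tensor functor $T\mapsto\mathfrak M(T)$ to this category from lattices in crystalline representations of ${\rm Gal}(B^{\rm al}/B)$. It has the following properties, all compatible with tensor operations.

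(a) $T$ and $\mathfrak M(T)$ become isomorphic over a fixed $\mathfrak S$-algebra that is faithfully flat over $\mathbb Z_p$.

(b) $D_{\rm crys}(T)\simeq(\varphi^*\mathfrak M/u)[1/p]$ as isocrystals. Also $D_{\rm dR}(T)\simeq(\varphi^*\mathfrak M/(u+p))[1/p]$, filtered by the images of $\varphi^*\mathfrak M\cap\varphi_{\mathfrak M}^{-1}((u+p)^i\mathfrak M)$.

(c) The functor $\mathcal G\mapsto\mathfrak M(T_p\mathcal G)$ is an equivalence from $p$-divisible groups over $W$ to the modules with $\mathfrak M\subset\varphi_{\mathfrak M}(\varphi^*\mathfrak M)\subset(u+p)^{-1}\mathfrak M$. Under (b), $\varphi^*\mathfrak M/u$ is the Dieudonné module of $\mathcal G_{\mathbb F}$.

## 2. Lifting Hodge classes

### Gauss points

**Lemma 2.1.** *Let $L$ be a finite extension of $B$, and let ${\rm Fil}_z$ be a family of Lagrangians of $D$ parametrized by ${\rm Spec}\,L[z]$. If ${\rm Fil}_0$ is admissible, then for every $r>0$ so is the value of the family at the Gauss point $|\sum c_iz^i|=\max|c_i|r^i$.*

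*Proof.* Let $\mathcal K$ be the completion of $L(z)$ for this norm. The integer (2) can only increase under specialization to $z=0$. Therefore no subisocrystal of $D$ defines a subbundle of positive degree at the Gauss point.

If $r\in p^{\mathbb Q}$, then $\mathcal K$ is discretely valued. It embeds in a complete discretely valued field with algebraically closed residue field, and 1.3(a) applies.

Suppose that $r\notin p^{\mathbb Q}$. Let $C'$ be the completed algebraic closure of $\mathcal K$, and put $\Delta={\rm Gal}(\mathcal K^{\rm al}/\mathcal K)$. We first show that
$$B_{\rm dR}^{\Delta}=L.\tag{3}$$

Adjoin $B^{\rm al}$ and compatible roots $z^{1/p^n}$ to $\mathcal K$, and complete. Since $r\notin|C^\times|$, the result is
$$\mathcal K_\infty=\Big\{\sum_{i\in\mathbb Z[1/p]}c_iz^i\ :\ c_i\in C,\ |c_i|r^i\to0\Big\}.$$
The group $\Delta$ contains elements fixing all $z^{1/p^n}$ and acting on the coefficients by any element of ${\rm Gal}(B^{\rm al}/L)$. It also contains an element $\gamma$ fixing $C$ with $\gamma z^{1/p^n}=\epsilon_nz^{1/p^n}$. Here $\epsilon=(\epsilon_n)$ is a compatible system of primitive $p^n$th roots of $1$, and we take $t=\log[\epsilon]$.

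Let $x\neq0$ be $\Delta$-invariant, and write $x=t^mx'$ with $x'$ a unit of $B_{\rm dR}^+$. By the Ax–Sen–Tate theorem, $\theta(x')$ lies in $\mathcal K_\infty$; write it as $\sum c_iz^i$. Invariance under $\gamma$ shows that only integers $i$ occur. The group ${\rm Gal}(B^{\rm al}/L)$ acts on each $c_i$ by the $(-m)$th power of the cyclotomic character. Hence $m=0$ and $c_i\in L$ (Tate 1967, §3.3).

The series $\tilde x=\sum c_i[z^\flat]^i$ converges in the Banach algebra $B_{\rm dR}^+/t^2$. Indeed, $p/[p^\flat]$ is the sum of $1$ and an element of square zero, so its integer powers are bounded. Up to bounded factors, the terms of the series are therefore Teichmüller lifts of elements tending to $0$.

Write $x-\tilde x=ty$ modulo $t^2$, with $y\in C'$. The elements of $\Delta$ that fix $\mathcal K_\infty$ fix $y$, so $y\in\mathcal K_\infty$. Since $\gamma[z^\flat]\equiv(1+t)[z^\flat]$, the equation $\gamma x=x$ gives
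$$\sum ic_iz^i=y-\gamma y .$$
The right side has no terms with integer exponent, so $c_i=0$ for $i\ne0$. Now $x-c_0$ is invariant and divisible by $t$. As we have seen, this forces $x-c_0=0$, which proves (3).

Let $Q\subset B_{\rm dR}$ be the field of fractions of $\mathbf B$. Since $L\otimes_BQ$ is a domain, $Q\cap L=B$, and so $Q^\Delta=B$.

Suppose that $\mathcal E(D,{\rm Fil})$ is not semistable. Its maximal destabilizing subbundle $\mathcal E'$ has positive degree and is stable under $\Delta$. It spans a subspace of $Q\otimes D$ stable under $\Delta$ and $\varphi$. The reduced echelon basis of this subspace is fixed by $\Delta$, so the subspace is $Q\otimes D'$ for a subisocrystal $D'\subset D$. Then $\mathcal E'$ is the subbundle defined by $D'$, contrary to the first paragraph. ∎

### Hodge lifts

Let $(G,X)\subset({\rm GSp}(V,\psi),X')$ be a Shimura datum of Hodge type, with no condition at $p$. Choose a finite family $s$ of tensors on $V$ whose stabilizer is $G$ (Deligne 1982, 3.1). Let $X^\vee$ be the $G(C)$-orbit of the Hodge filtrations of the points of $X$. It is a flag variety of dimension $\dim X$.

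Let $A_0$ be a polarized abelian variety over $\mathbb F$, equipped with a symplectic similitude
$$m=(\eta,\delta)\colon\mathbb A'\otimes V\to H(A_0).$$
A *lift* of $A_0$ is a polarized abelian variety $A$ with good reduction over a finite extension of $B$, together with a quasi-isogeny from its reduction to $A_0$ respecting the polarizations up to a scalar. We call it a *Hodge lift* if there is an isomorphism $\beta\colon V\to H_1(A,\mathbb Q)$ such that

- $\beta$ carries $h_x$, for some $x\in X$, to the Hodge structure of $A$, and
- $\beta(s)=m(s)$ under (1); equivalently, $\beta^{-1}m\in G(\mathbb A'_C)$.

The Hodge filtration of a Hodge lift lies in $\delta(X^\vee)$.

**Theorem 2.2.** *If $A_0$ has one Hodge lift, then every lift whose Hodge filtration lies in $\delta(X^\vee)$ is a Hodge lift.*

*Proof.* Being a Hodge lift is invariant under isogeny. We may therefore suppose that $A_0$ is principally polarized and that the lifts are points of $\mathcal M$. The definition makes sense for every $C$-point of $\mathcal M$, and by 1.2(b) it depends only on the image of the point under $\pi$. Put $\mathcal N=\pi^{-1}(\delta X^\vee)$. This space is smooth of dimension $\dim X$.

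We claim that if $y\in\mathcal N(C)$ is Hodge, then so is every $C$-point of its connected component $\mathcal N^\circ$.

Let $K'_p\subset{\rm GSp}(\mathbb Q_p)$ be the stabilizer of $\beta^{-1}(T_pA_y)$, and put $K_p=K'_p\cap G(\mathbb Q_p)$. Choose small prime-to-$p$ levels so that $Y={\rm Sh}_{K_pK^p}(G,X)$ is a smooth closed subvariety of the Siegel variety of level $K'_pK'^p$ (Deligne 1971, 1.15; Kisin 2010, 2.1.2). Define $\Theta$ using $\eta$. Then $\Theta(y)=[x,\beta^{-1}\eta]$ lies in $Y$.

Over $Y$, the tensors $s$ define sections of the $\ell$-adic local systems and horizontal sections of the de Rham bundles (Kisin 2010, §2.2). At each point of $Y$, their values are the images of $s$ under an isomorphism from $V$ to Betti homology that carries a point of $X$ to the Hodge structure.

Let $\mathcal U$ be a smooth connected analytic subspace of $\Theta^{-1}(Y)$ containing $y$. On $\mathcal U$, these sections and the constant sections $m(s)$ agree at $y$. By 1.2(a) they agree everywhere. Thus all $C$-points of $\mathcal U$ are Hodge.

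First take $\mathcal U$ to be a small polydisc in $Y$ around $\Theta(y)$, lifted to $\mathcal M$ by 1.2(c). Its points are Hodge, so it lies in $\mathcal N$. Having dimension $\dim X$, it contains a neighbourhood of $y$ in $\mathcal N$. The closed analytic subset $\Theta^{-1}(Y)\cap\mathcal N^\circ$ of the smooth connected space $\mathcal N^\circ$ therefore has an interior point, and so equals $\mathcal N^\circ$. Taking $\mathcal U=\mathcal N^\circ$ proves the claim.

It follows that $\pi(\mathcal N)$ is the union of two open subsets of $\delta X^\vee$: the image of the Hodge components and the image of the others. They are disjoint, because a nonempty open set contains a $C$-point. It remains to join the filtrations of any two lifts in $\mathcal N$ by a path in $\pi(\mathcal N)$.

Over some finite extension $L$ of $B$, the two filtrations lie in a common big cell of $\delta X^\vee$, which is an affine space. So they are the values at $0$ and $1$ of a family over $\mathbb A^1_L$. In the Berkovich line over $C$, the Gauss points of radius $r\in[0,1]$ centred at $0$ and at $1$ form a path from $0$ to $1$. By Lemma 2.1 and 1.3(b), this path maps into $\pi(\mathcal N)$. ∎

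## 3. Motives over $\mathbb F$

### CM-motives and their reductions

Betti homology identifies the category $\mathsf{CM}$ of CM-motives over $\mathbb Q^{\rm al}$ with ${\rm Rep}(S)$, where $S=\varprojlim S^K$ is the Serre group. For a Galois CM-field $K$, the characters of $S^K$ are the functions $\chi\colon{\rm Gal}(K/\mathbb Q)\to\mathbb Z$ for which $\chi(\tau)+\chi(\iota\tau)$ is constant. Here $\iota$ is complex conjugation and $\chi(\tau)=\langle\chi,\tau\mu^S\rangle$.

A *CM-type* is a character with values in $\{0,1\}$ for which this constant is $1$. Each CM-type occurs in $H_1$ of a simple CM abelian variety, unique up to isogeny, and it occurs there with multiplicity one.

Let $P\subset S$ be the Weil-number protorus, with image $P^K$ in $S^K$, and let $\Gamma_v\subset{\rm Gal}(K/\mathbb Q)$ be the decomposition group. By the Shimura–Taniyama formula, $\chi$ is trivial on $P$ if and only if its sum over every coset $\tau\Gamma_v$ is zero (see Milne 1999). We write $\Phi\sim\Phi'$ if two CM-types agree on $P$.

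By 1.1, $A\mapsto H(A_0)$ extends to a tensor functor $H$ on $\mathsf{CM}$. We fix a tensor isomorphism
$$H(M)\simeq\mathbb A'\otimes M.\tag{4}$$
Over $\mathbb A_f^p$ we take the comparison isomorphism. One exists over $B$ because torsors under tori over $B$ are trivial, and the transition maps between the $S^K$ have tori as kernels.

The objects of $\mathsf{CM}^P={\rm Rep}(S/P)$ have slope $0$. On them there are fibre functors
$$\omega_f(M)=H(M)^{F=1},\qquad\omega_\infty(M)=\{w\in\mathbb C\otimes M: h(i)\bar w=w\},$$
over $\mathbb A_f$ and $\mathbb R$ respectively.

Let $A,A'$ be CM abelian varieties with homology $V,V'$. The Frobenius endomorphisms of their reductions generate a Zariski dense subgroup of the image of $P$. So Tate's theorem (Tate 1966; Waterhouse and Milne 1971 at $p$) says that
$$\mathbb A'\otimes{\rm Hom}^0(A_0,A'_0)=\mathbb A'\otimes{\rm Hom}(V,V')^P.\tag{5}$$

### The cocycle

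Write $\Omega$ for $\mathbb Q^{\rm al}$ when it is used as a field of coefficients, and $M_\chi$ for the $\chi$-eigenspace of $\Omega\otimes M$. Put
$$\mathcal C=(\Omega\otimes\mathbb A')^\times/\Omega^\times .$$

Suppose that $A$ and $A'$ are simple. Then $\Omega\otimes{\rm End}^0(A)$ and $\Omega\otimes{\rm End}^0(A')$ contain the projectors onto the eigenlines of $S$. Applying these projectors to (5), we find unique elements $c(\Phi,\Phi')\in\mathcal C$ such that
$$\Omega\otimes{\rm Hom}^0(A_0,A_0')=\bigoplus_{\Phi\sim\Phi'}c(\Phi,\Phi')\cdot{\rm Hom}_\Omega(V_\Phi,V'_{\Phi'}).\tag{6}$$
By additivity, (6) holds for all CM abelian varieties. The function $c$ is Galois-equivariant, and composition of homomorphisms gives
$$c(\Phi,\Phi)=1,\qquad c(\Phi,\Phi')\,c(\Phi',\Phi'')=c(\Phi,\Phi'').\tag{7}$$

**Lemma 3.1.** *If $\Phi_1\sim\Phi_1'$, $\Phi_2\sim\Phi_2'$, and $\Phi_1+\Phi_2=\Phi_1'+\Phi_2'$, then*
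$$c(\Phi_1,\Phi_1')\,c(\Phi_2,\Phi_2')=1 .$$

*Proof.* If $\Phi_1=\Phi_2$, then all four types are equal. So assume that $\Phi_1\neq\Phi_2$.

Let $K$ be a Galois CM-field over which the four types are defined. Let $A_i$ be the abelian variety with $K$-action whose homology $V_i$ is a line over $K$ on which $S$ acts by $\Phi_i$. Define $A'_i$ and $V_i'$ similarly.

The group $P$ fixes ${\rm Hom}_K(V_i,V_i')$. By (5), there is therefore a $K$-linear quasi-isogeny $f_i\colon A_{i,0}\to A'_{i,0}$. By (6), its component at the inclusion $K\subset\Omega$ represents $c(\Phi_i,\Phi'_i)$. It suffices to show that $f_1\otimes_Kf_2$ is the realization of a map of Hodge structures
$$V_1\otimes_KV_2\to V_1'\otimes_KV_2'.$$

Choose polarizations of the four varieties inducing $\iota$ on $K$. Two such polarizations of $A_{i,0}$ differ by a totally positive element of $K$, because $K$ is its own commutant in ${\rm End}^0(A_{i,0})$. We may therefore arrange that the $f_i$ respect the polarizations.

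Put $A=A_1\times A_2$, $A'=A_1'\times A_2'$, and $f=f_1\times f_2$. Then $V=V_1\oplus V_2$ is a skew-hermitian plane over $K$. Let $T\subset{\rm GU}(V)$ be the image of $S$, and let
$$G={\rm SU}(V)\rtimes T\quad\text{act on }V\oplus V\text{ by}\quad(g,t)\mapsto(gt,t).$$
With the Hodge structure of $A\times A$, this defines a Shimura datum of Hodge type. (The Hodge structure acts nontrivially on the $\mathbb Q$-simple group ${\rm SU}(V)$ because $\Phi_1\ne\Phi_2$.)

Take $m$ to be the identification (4) for $A_0\times A_0$. It differs from (1) by a point of $T$, so $A\times A$ is a Hodge lift. Through $f\times1$, the variety $A'\times A$ is a second lift.

The Hodge filtrations of $A$ and $A'$ give two $K$-stable Lagrangians of $C\otimes V$. Since $\Phi_1+\Phi_2=\Phi'_1+\Phi'_2$, they meet each eigenplane $V_\tau$ of $K$ in subspaces of the same dimension. The group ${\rm SU}(V)_C$ is a product of groups ${\rm SL}(V_\tau)$, one for each pair $\{\tau,\iota\tau\}$, so it carries one Lagrangian to the other. By Theorem 2.2, $A'\times A$ is a Hodge lift.

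Now $\bigwedge^2_KV=V_1\otimes_KV_2$ is canonically a direct summand of $V\otimes V$. Its identity map, from the second copy of $V$ to the first, is a tensor on $V\oplus V$. This tensor is fixed by $G$ because $\det_K(gt)=\det_K(t)$. Hence $f\times1$ carries it to a Hodge tensor on $A'\times A$. That tensor is $\det_Kf=f_1\otimes_Kf_2$. ∎

**Proposition 3.2.** *The differences $\Phi'-\Phi$ with $\Phi\sim\Phi'$ generate $X^*(S/P)$. There is a unique homomorphism $c\colon X^*(S/P)\to\mathcal C$ with $c(\Phi'-\Phi)=c(\Phi,\Phi')$, and it is Galois-equivariant.*

*Proof.* It suffices to work with $S^K$, where $K$ contains an imaginary quadratic field $k$ in which $p$ splits. Then $\Gamma_0={\rm Gal}(K/k)$ is a union of cosets $\tau\Gamma_v$, which we call blocks.

For each subset $I\subset\Gamma_0$ there is exactly one CM-type $\Phi_I$ whose restriction to $\Gamma_0$ is the indicator function of $I$. We have $\Phi_I\sim\Phi_J$ if and only if $I$ and $J$ have equally many elements in each block. Likewise, $X^*(S^K/P^K)$ is the group of functions on $\Gamma_0$ with sum zero on each block.

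Choose a base point $o$ in each block. The characters $\Phi_{\{\tau\}}-\Phi_{\{o\}}$, with $\tau\ne o$ in the block of $o$, form a basis. Define $c$ on this basis by the required formula. By (7), the formula then holds for $\Phi_{\{\tau\}}-\Phi_{\{\rho\}}$ whenever $\rho$ and $\tau$ lie in one block.

For such $\rho,\tau$, and a subset $I$ containing neither,
$$\Phi_{I\cup\{\rho\}}+\Phi_{\{\tau\}}=\Phi_{I\cup\{\tau\}}+\Phi_{\{\rho\}} .$$
Lemma 3.1 gives $c(\Phi_{I\cup\{\rho\}},\Phi_{I\cup\{\tau\}})=c(\Phi_{\{\rho\}},\Phi_{\{\tau\}})$. So the formula holds for two subsets that differ by one exchange within a block.

Any two equivalent subsets are joined by a chain of such exchanges, so (7) gives the formula in general. Uniqueness implies equivariance and compatibility as $K$ grows. ∎

### The category $\mathsf{Mot}(\mathbb F)$

**Theorem 3.3.** *There is a unique $\mathbb Q$-valued fibre functor $\omega_0\subset\omega_f$ on $\mathsf{CM}^P$ such that $\mathbb A_f\otimes\omega_0=\omega_f$ and*
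$$\omega_0({\rm Hom}(V,V')^P)={\rm Hom}^0(A_0,A'_0)\tag{8}$$
*for all CM abelian varieties $A,A'$. Moreover, $\mathbb R\otimes\omega_0\approx\omega_\infty$.*

*Proof.* The $\Omega$-subspace $\bigoplus_\chi c(\chi)M_\chi$ of $\Omega\otimes H(M)$ is Galois-stable. It therefore descends to a $\mathbb Q$-structure $\omega_0(M)$ on $H(M)$. This is functorial in $M$, and it is compatible with tensor products because $c$ is a homomorphism. Equation (8) is (6).

By Proposition 3.2, every object of $\mathsf{CM}^P$ is a direct summand of a sum of tensor products of objects ${\rm Hom}(V,V')^P$. This proves uniqueness. It also shows that $F$ fixes $\omega_0(M)$, whence $\mathbb A_f\otimes\omega_0=\omega_f$.

For the last assertion, fix $K$ and put $U=S^K/P^K$. The torus $U_{\mathbb R}$ is compact, so every class in $H^1(\mathbb R,U)$ is represented by an element $a\in U(\mathbb R)$ with $a^2=1$. Choose a polarized $A$ whose homology $V$ involves exactly the CM-types of $K$. Then $M={\rm End}(V)^P$ is a faithful representation of $U$, with the invariant quadratic form $q(f)={\rm Tr}(f^\dagger f)$.

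The form $q$ is positive definite on $\omega_0(M)={\rm End}^0(A_0)$, by the positivity of the Rosati involution. It is positive definite on $\omega_\infty(M)$ because it polarizes the Hodge structure $M$. Twisting by $a$ changes the sign of $q$ on the $(-1)$-eigenspace of $a$. Hence the class comparing the two fibre functors on ${\rm Rep}(U)$ is trivial.

For each $K$, the isomorphisms between the two functors thus form a nonempty compact set. The inverse limit of these sets is nonempty. ∎

Thus $\omega_0$ satisfies the conditions of Milne 2009a, 2.2, and we define $\mathsf{Mot}(\mathbb F)$ from it as he does. Its objects are the direct summands of symbols $RM$, for $M\in\mathsf{CM}$, and
$${\rm Hom}(RM,RN)=\omega_0({\rm Hom}(M,N)^P)\subset{\rm Hom}(H(M),H(N)).$$
The functor $H$ is defined on $\mathsf{Mot}(\mathbb F)$, and each of its components is faithful. By (8), the morphisms $RV\to RV'$ are precisely the elements of ${\rm Hom}^0(A_0,A_0')$, with their usual realizations. Other choices of $\omega_0$ are discussed in 5.5.

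## 4. The statement of Conjecture LR+

From now on, $(G,X)$ is a Shimura $p$-datum of Hodge type. This means that $G$ is reductive over $\mathbb Z_{(p)}$ and has a closed embedding into ${\rm GSp}(V_{(p)},\psi)$, with $\psi$ perfect, that defines an embedding of Shimura data. We choose tensors $s$ on $V_{(p)}$ whose stabilizer is $G$ (Kisin 2010, 1.3.2).

Let $Z$ be the centre of $G$, $\nu$ the similitude character, and $E$ the reflex field. Let $\mu$ be a cocharacter of $G_W$ in the conjugacy class of the $\mu_x$.

### The set $\mathcal L(G,X)$

**4.1.** A special point $x\in X$ defines a homomorphism $S\to G_{\mathbb Q}$, and hence a tensor functor
$$M_x\colon{\rm Rep}(G_{\mathbb Q})\to\mathsf{CM}\xrightarrow{R}\mathsf{Mot}(\mathbb F).$$
Let $A_x$ be the polarized CM abelian variety with homology $(V,h_x)$. The set $\mathcal L(G,X)$ consists of the isomorphism classes of triples $(M_x,\eta,\Lambda)$, where

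- $\eta$ is a tensor isomorphism from the standard $\mathbb A_f^p$-valued fibre functor to the prime-to-$p$ realization of $M_x$;
- $\Lambda$ is the image of the standard $W$-lattices under a tensor isomorphism $\delta$, from the standard $B$-valued fibre functor to the crystalline realization of $M_x$, such that
$$\delta^{-1}F\delta=g\,\sigma\,\mu(p)^{-1}\quad\text{for some }g\in G(W).\tag{9}$$

To give $\eta$ or $\delta$ is to give its value on $V$, carrying $s$ to the realization of $s$. Since $G(W)=G(B)\cap{\rm GL}(V_W)$, the system $\Lambda$ is determined by the lattice $\Lambda(V)$.

The group $G(\mathbb A_f^p)$ acts through $\eta$, and $Z(\mathbb Q_p)$ acts through $\Lambda$. The Frobenius operator ${\rm Fr}$ sends $\Lambda$ to $F^{[E_v:\mathbb Q_p]}\Lambda$.

This is the definition of Milne 2009a, §3, with two harmless changes. He also divides by the closure of $Z(\mathbb Z_{(p)})$ in $Z(\mathbb A_f^p)$. For Hodge type this group is already closed, and it acts through automorphisms of $M_x$ preserving $\Lambda$. Also, he writes strong divisibility as $F\Lambda=\mu(p)^{-1}\Lambda$, whereas (9) says $F(\mu(p)\Lambda)=\Lambda$. The map $\Lambda\mapsto F\Lambda$ is a functorial equivariant bijection from his lattices to ours.

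### Integral models and special points

**4.2.** Let ${\rm Sh}_p$ be the Shimura variety of level $G(\mathbb Z_p)$, in the limit over prime-to-$p$ levels. It is a closed subscheme of the generic fibre of the Siegel moduli scheme $\mathcal S'$ over $\mathcal O_{E,(v)}$. Let $\mathcal S^-$ be its closure. The canonical integral model $\mathcal S$ is the normalization of $\mathcal S^-$ (Kisin 2010; Kim and Madapusi Pera 2016).

A point $y$ of ${\rm Sh}_p$ over a finite extension of $B$ gives an abelian variety $A_y$ with good reduction and Hodge tensors $s_y$. The integral comparison theorem provides an isomorphism $\delta$ from $V_W$ to the Dieudonné module of $A_{y,0}$ that carries $s$ to $s_y$ and satisfies (9) (Kisin 2017, 1.1.12; Kim and Madapusi Pera 2016, 2.5).

**4.3.** A point of $\mathcal S(\mathbb F)$ or $\mathcal S^-(\mathbb F)$ is *isogenous to a special point* if it is the reduction of some $y$ as above for which there exist a special $x\in X$ and a quasi-isogeny $A_{y,0}\to A_{x,0}$ respecting the polarizations up to a scalar and the $\ell$-adic and crystalline components of $s$. The *special-points conjecture* says that every point has this property.

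Given such a quasi-isogeny, transport the level structure and the Dieudonné module of $A_{y,0}$ to $A_{x,0}$. By 4.2, this gives a triple $(M_x,\eta,\Lambda)$.

In particular, when $y$ is itself a special point $[x,a]$, the natural isogeny $A_y\to A_x$ gives an element $r(y)\in\mathcal L(G,X)$. On special points over $B$, this is the map $\mathcal M(W(\mathbb F))\to\mathcal L$ of Milne 2009a, 5.7.

Conjecture LR+ asks for a functorial equivariant bijection $\mathcal L(G,X)\to\mathcal S(\mathbb F)$. We require in addition, as Milne does in his §6, that it send $r(y)$ to the reduction of $y$.

## 5. Proof of Conjecture LR+ for Shimura varieties of Hodge type

### The map to the Siegel variety

Let $(M_x,\eta,\Lambda)$ be a triple. By (9), $\Lambda(V)$ is a Dieudonné lattice in $D(A_{x,0})$, and it is self-dual up to a power of $p$. It therefore defines an abelian variety $A_\Lambda$ with a $p$-power quasi-isogeny to $A_{x,0}$ and a polarization of degree prime to $p$. Together with $\eta(V)$, this is a point
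$$j(M_x,\eta,\Lambda)\in\mathcal S'(\mathbb F).$$

**Lemma 5.1.** *Two triples have the same image under $j$ if and only if they are isomorphic.*

*Proof.* Let $\alpha$ be an isomorphism of triples. By (8), $\alpha(V)$ is a quasi-isogeny. It matches the lattices and the level structures, and it respects the polarizations up to the scalar $\alpha(\nu)\in\mathbb Q^\times$. So the two points of $\mathcal S'(\mathbb F)$ are equal.

Conversely, an equality of the two points is given by a quasi-isogeny $f\colon A_{x,0}\to A_{x',0}$ with $f\eta(V)=\eta'(V)$ and $f\Lambda(V)=\Lambda'(V)$. Consider the tensor isomorphism $\eta'\eta^{-1}$. By (8), its value on $V$ is the realization of an isomorphism in $\mathsf{Mot}(\mathbb F)$.

The representations with this property are stable under sums, tensor products, duals, and direct summands. Since $V$ is faithful, they are all the representations of $G_{\mathbb Q}$. The realization is faithful, so we obtain a tensor isomorphism $M_x\to M_{x'}$ extending $f$. It carries $\eta$ to $\eta'$ and $\Lambda$ to $\Lambda'$. ∎

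### Lifting a $G$-motive

**Proposition 5.2.** *For every triple $(M_x,\eta,\Lambda)$, there is a point $y\in{\rm Sh}_p(B)$ reducing to $j(M_x,\eta,\Lambda)$. It can be chosen so that the quasi-isogeny $A_{y,0}=A_\Lambda\to A_{x,0}$ respects all components of $s$.*

*Proof.* Choose $\delta$ and $g$ as in (9), and put
$$\mathfrak M=\mathfrak S\otimes V_{(p)},\qquad\varphi_{\mathfrak M}=\sigma^{-1}(g)\,\mu(u+p)^{-1}.$$
By 1.4(c), $\mathfrak M$ corresponds to a $p$-divisible group $\mathcal G$ over $W$. The Frobenius on $\varphi^*\mathfrak M/u=V_W$ is $g\sigma\mu(p)^{-1}$. Thus $\delta$ identifies $\mathcal G_{\mathbb F}$ with $A_\Lambda[p^\infty]$.

The form $\psi$ is a perfect pairing on $\mathfrak M$ with values in a rank-one module whose Frobenius lies in $W^\times(u+p)^{-1}$. Since $\mathbb F$ is algebraically closed, this module is isomorphic to $\mathfrak M(\mathbb Z_p(1))$. So $\psi$ defines a principal quasi-polarization of $\mathcal G$. After multiplication by an element of $\mathbb Z_p^\times$, it lifts that of $A_\Lambda$. By the Serre–Tate theorem and Grothendieck's existence theorem, we obtain a polarized abelian scheme $A$ over $W$ lifting $A_\Lambda$.

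The tensors $s$ on $\mathfrak M$ are fixed by $\varphi_{\mathfrak M}$. By full faithfulness, they come from Galois-invariant tensors $s_p$ on $T_pA$. By 1.4(a), the isomorphisms $V_{\mathbb Z_p}\to T_pA$ carrying $s$ to $s_p$ form a $G$-torsor over $\mathbb Z_p$. Lang's theorem and Hensel's lemma give
$$(V_{\mathbb Z_p},s)\approx(T_pA,s_p).\tag{10}$$

Reduction modulo $u$ and modulo $u+p$ gives, by 1.4(b), two isomorphisms from $V_B$ to $D_{\rm crys}(T_pA)=D_{\rm dR}(T_pA)$. The first is $\delta$. The second carries the weight-zero space of $\mu$ to the Hodge filtration. Both carry $s$ to $D_{\rm crys}(s_p)$, so they differ by an element of $G(B)$. Hence the Hodge filtration of $A$ lies in $\delta(X^\vee)$.

Now $A_x$ is a Hodge lift of $A_{x,0}$ for $m=(\eta,\delta)$. By Theorem 2.2, so is $A$. Let $\beta\colon V\to H_1(A,\mathbb Q)$ and $x'\in X$ be as in the definition of a Hodge lift.

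The de Rham component of the Hodge tensor $\beta(s)$ is $\delta(s)$. By 1.1, its $p$-adic étale component is therefore $s_p$. It follows from (10) that $\beta^{-1}(T_pA)=g_pV_{\mathbb Z_p}$ for some $g_p\in G(\mathbb Q_p)$. Thus $(A,\eta)$ is the point of the Siegel variety defined by
$$y=[x',\ \beta^{-1}\eta\cdot g_p]\in{\rm Sh}_p(C).$$
This point is rational over $B$ because its image in the Siegel variety is. The last assertion holds because $s_y=\beta(s)=m(s)$. ∎

### The main theorem

**Theorem 5.3.** *Let $(G,X)$ be a Shimura $p$-datum of Hodge type.*

(a) *The map $j$ is an injection $\mathcal L(G,X)\to\mathcal S^-(\mathbb F)$. It commutes with $G(\mathbb A_f^p)$, $Z(\mathbb Q_p)$, and ${\rm Fr}$. For every special point $y$, it sends $r(y)$ to the reduction of $y$.*

(b) *Its image is the set of points isogenous to a special point. In particular, $j$ is bijective if and only if the special-points conjecture holds.*

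(c) *Suppose that $\mathcal S(\mathbb F)\to\mathcal S'(\mathbb F)$ is injective for some Siegel embedding, so that $\mathcal S(\mathbb F)=\mathcal S^-(\mathbb F)$. Then $j\colon\mathcal L(G,X)\to\mathcal S(\mathbb F)$ is independent of the choice of such an embedding, and it is functorial for morphisms between such $p$-data.*

*Proof.* (a) The map is well defined and injective by Lemma 5.1, and it takes values in $\mathcal S^-(\mathbb F)$ by Proposition 5.2. The assertions about $G(\mathbb A_f^p)$ and $r(y)$ follow from the definitions. The relative Frobenius isogeny $A_\Lambda\to A_\Lambda^{(p)}$ identifies the Dieudonné module of its target with $F\Lambda(V)$, and it transports the level structure. This gives the assertion about ${\rm Fr}$.

Let $z\in Z(\mathbb Q_p)\subset\mathbb Q_p\otimes{\rm End}_G(V)$, and let $y$ be as in Proposition 5.2. The algebra ${\rm End}_G(V)$ acts up to isogeny on $A_y$ and $A_x$, compatibly with the quasi-isogeny between their reductions. The Hecke translate $yz$ is obtained by replacing $T_pA_y$ with $zT_pA_y$. This replaces the Dieudonné module $\Lambda(V)$ with $z\Lambda(V)$. So $yz$ reduces to $j(M_x,\eta,z\Lambda)$.

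(b) By Proposition 5.2, every point of the image is isogenous to a special point. Conversely, 4.3 attaches a triple to any point isogenous to a special point, and $j$ sends that triple to the given point.

(c) Let $f\colon(G_1,X_1)\to(G_2,X_2)$ be a morphism, and let $V_1,V_2$ be the chosen symplectic representations. The characters $\nu_1$ and $\nu_2\circ f$ agree on the weight torus. They are therefore equal, because the connected centre of $G_1$ is compact over $\mathbb R$ modulo that torus. After changing the sign of $\psi_2$ if necessary, $V_1\oplus V_2$ is a Siegel embedding of $(G_1,X_1)$.

Apply Proposition 5.2 to this embedding and an element $\mathbf m\in\mathcal L(G_1,X_1)$, obtaining a point $y$. Its abelian variety is $A_y\times A_{f(y)}$. The isomorphism of the reduction with $A_\Lambda$ respects the level structures, and hence the two factors. So $y$ reduces to $j_1(\mathbf m)$ and $f(y)$ reduces to $j_2(f\mathbf m)$. Since the morphism of canonical models commutes with reduction, $fj_1=j_2f$. Taking $f$ to be the identity gives independence of the embedding. ∎

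**5.4.** The two hypotheses are known to hold.

The special-points conjecture was proved by Zink (1983) for simple data of PEL-type and by Kisin (2017, 2.2.3) for data of Hodge type; see Kim and Madapusi Pera 2016 for $p=2$.

The injectivity in (c) is due to Xu (2020). It also follows from the special-points conjecture. Given two points of $\mathcal S(\mathbb F)$ with the same image, 4.3 gives two triples, and these are isomorphic by Lemma 5.1. So the two points have the same crystalline tensors, and such points are equal (Kisin 2017, 1.3.11).

We conclude that *Conjecture LR+ holds on the category of Shimura $p$-data of Hodge type, and in particular for those of PEL-type.* We do not consider here the extension to abelian type.

### Complements

#### Other choices of $\omega_0$

Milne defines $\mathsf{Mot}(\mathbb F)$ from any $\mathbb Q$-valued fibre functor $\omega$ on $\mathsf{CM}^P$ equipped with local isomorphisms. These must be adelic for his level structures to be defined. So a choice is a functor $\omega$ with an isomorphism $\mathbb A\otimes\omega\to\omega_f\times\omega_\infty$, where $\mathbb A$ is the adèle ring of $\mathbb Q$.

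The compatibility with special points in Theorem 5.3 uses the canonical choice $\omega_0$. The functor $\mathcal L$ itself does not depend on the choice.

**Proposition 5.5.** *For every choice $\omega$, there is an equivariant isomorphism of functors $\mathcal L\to\mathcal L_\omega$.*

*Proof.* Put $N=X^*(S/P)$ and $\mathcal I=(\Omega\otimes\mathbb A)^\times/\Omega^\times$. Comparing the eigenlines of $\omega_0$ and $\omega$ gives a Galois-equivariant homomorphism $d\colon N\to\mathcal I$. Let $Y\supset N$ be the group of characters of $S$ of weight zero.

The torsion-free group $Y/N$ is divisible. Indeed, let $\chi\in Y$, and enlarge $K$ so that $\iota\notin\Gamma_v$ and the local degree is multiplied by a multiple of $n$. Then all the coset sums of $\chi$ become divisible by $n$, and so they are $n$ times the coset sums of another element of $Y$.

The obstruction to extending $d$ to $Y$ therefore lies in a $\mathbb Q$-vector space, namely ${\rm Ext}^1(Y/N,\mathcal I)$ in the category of discrete Galois modules. Its restriction to level $K$ lies in
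$$H^1(\mathbb Q,{\rm Hom}(Y^K/N^K,\mathcal I)).$$
This group is killed by $[K:\mathbb Q]$, because $H^1(K,\mathcal I)=0$ by class field theory. So the restriction is zero, and $d|N^K$ extends to $Y^K$.

The torus with character group $Y^K$ is $S^K/w(\mathbb G_m)$, which is isomorphic to the norm-one torus of $K$ over its maximal real subfield. By the Hasse norm theorem, the extension is represented by an adelic point of this torus. By Hilbert's Theorem 90, that point lifts to $S^K(\mathbb A)$. Its finite part carries $\omega_0$ to $\omega$ on ${\rm Rep}(S^K/P^K)$.

The elements with this property form a nonempty closed subset of the compact group $S^K(\mathbb A_f)/S^K(\mathbb Q)$. We can therefore choose a compatible family $(a_K)$ of them.

Send $(M_x,\eta,\Lambda)$ to $(M_x,a_K\eta,a_K\Lambda)$, for $K$ large. Changing the representative $a_K$ changes the triple by an automorphism of $M_x$. Conjugation by $a_K$ turns isomorphisms for $\omega_0$ into isomorphisms for $\omega$. So the map is well defined and bijective, and it is visibly equivariant and functorial. ∎

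#### The rationality conjecture

Theorem 3.3 also gives a new proof of the rationality conjecture for CM abelian varieties. Hodge classes on $A$ lie in $\omega_0$ because they are morphisms from the unit object of $\mathsf{CM}$. Divisor classes on $A_0$ lie in $\omega_0$ by (8). Their intersection numbers therefore lie in $\omega_0(\mathbf 1)=\mathbb Q$.
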